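\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\QGr}{QGr}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\ad}{ad}
\def\Fscr{\mathcal F}
\def\Lscr{\mathcal L}
\def\Mscr{\mathcal M}
\def\Oscr{\mathcal O}
\def\op{\mathrm{op}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1)}}

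\title{Birationally rigid noncommutative surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quadratic transforms of Presotto and Van den Bergh show that many different noncommutative surfaces share a function field. We show that the opposite can happen one dimension higher. Two central extensions of Sklyanin algebras of infinite order, which form the largest family of noncommutative deformations of $\mathbb P^3$, are birational if and only if they are isomorphic or anti-isomorphic. This follows from a noncommutative Segre--Manin theorem: minimal noncommutative del Pezzo surfaces of elliptic type and degree at most three are birationally rigid, and all birational maps between them factor into Geiser and Bertini involutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All fields in this paper have characteristic zero, and $k$ is an algebraically closed one. A noetherian connected graded domain $A$ defines a noncommutative projective variety \cite{AZ}. Its function field is the degree zero part $\Frac_0(A)$ of the graded ring of fractions, and two such varieties are birational if their function fields are isomorphic.

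The basic surfaces come from three dimensional Sklyanin algebras \cite{AS,ATV1}. Such an algebra $A$ is attached to an elliptic curve $E$, a line bundle $\Lscr$ of degree $d$ and a translation $\tau$. We always take $\tau$ of infinite order. There is a central element $g$ of degree $h$ such that $A/gA$ is the twisted homogeneous coordinate ring $B(E,\Lscr,\tau)$, and there are two cases:
\begin{enumerate}[(i)]
\item $A$ is quadratic, $(d,h)=(3,3)$, and $A$ defines a noncommutative $\mathbb P^2$;
\item $A$ is cubic, $(d,h)=(2,4)$, and $A$ defines a noncommutative $\mathbb P^1\times\mathbb P^1$.
\end{enumerate}

Presotto and Van den Bergh \cite{PV} constructed birational transformations between these surfaces, and Presotto \cite{Pr} showed that these quadratic transforms are invertible up to inner morphisms. Birational transformations built from Van den Bergh's blowups \cite{VdB3} were studied further by Rogalski, Sierra and Stafford \cite{RSS3} and by Rains \cite{Ra}, and minimal models in \cite{RSS2}. A birational classification needs more than such constructions, namely control over an \emph{arbitrary} isomorphism of function fields. The standard invariant is the curve $E$ with its translation, which is recovered from a valuation \cite{Ar}. It cannot separate varieties containing the same curve.

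We obtain this control for a class of surfaces over non-closed fields, and through them for threefolds. By \cite{Py} the noncommutative deformations of $\mathbb P^3$ fall into six families. The one of largest dimension consists of the \emph{central extensions} of Le Bruyn, Smith and Van den Bergh \cite{LSV}. These are the connected graded algebras $C$ with a central regular element $\zeta\in C_1$ such that $C/\zeta C$ is a quadratic Sklyanin algebra.

\begin{theorem*}[Theorem \ref{thm:U} and Corollary \ref{cor:P3}]
Let $C$ and $C'$ be central extensions of quadratic Sklyanin algebras over $k$. Then $\Frac_0(C)\cong\Frac_0(C')$ if and only if $C'\cong C$ or $C'\cong C^{\op}$. More generally, a filtered deformation of a three dimensional Sklyanin algebra is determined by its skew field of fractions, up to isomorphism or anti-isomorphism.
\end{theorem*}

So, up to passing to the opposite algebra, all moduli of these noncommutative $\mathbb P^3$s are birational invariants. None of them is birational to a four dimensional Sklyanin algebra, or to the product of a Sklyanin plane with a line.

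The reason is that $\Frac_0(C)$ is the function field of a noncommutative cubic surface over its centre. In \S\ref{sec:elliptic} we describe noncommutative del Pezzo surfaces over any field $F$ through the coordinate ring of the complement of $E$, which we call an elliptic algebra. In \S\ref{sec:minimal} we single out the \emph{minimal} ones, those of finite global dimension with $K_0$ of rank one. They play the role of smooth del Pezzo surfaces of Picard rank one. Our main result is the counterpart of the theorems of Segre and Manin \cite{Ma,Is}.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $R$ be a minimal elliptic $F$-algebra of degree $d\le3$ and $D=\Frac(R)$. Let $R'\subset D$ be any elliptic $F$-algebra with $\Frac(R')=D$, of degree $d'$.
\begin{enumerate}
\item $d'\le d$, with equality if and only if $R'$ is minimal.
\item If $d'=d$, then $R'=z\gamma(R)z^{-1}$ with $z\in D^*$ and $\gamma$ a composition of Geiser and Bertini involutions. In particular $R'\cong R$ or $R'\cong R^{\op}$.
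\item If $d=1$, then $\Out_F(D)\cong\Aut_F(R)$, and this group is finite.
\end{enumerate}
\end{theorem*}

\begin{remark}
The classical Geiser and Bertini involutions change the sign of the Poisson bracket defined by $E$. Accordingly their noncommutative versions are \emph{anti}-automorphisms of $D$, which explains the appearance of $R^{\op}$.
\end{remark}

The proof follows the classical method of Noether and Fano. The difficulty is that there is no resolution of the birational map on which to compute intersection numbers. In \S\ref{sec:NF} we replace it by Hochschild duality, which shows that a certain part of $\Ext^1$ between two members of a pencil is visible on every model. This gives a Noether--Fano inequality. In \S\ref{sec:nobase} we show that a birational map without base points is inner. In \S\ref{sec:GB} we construct the involutions, use them to remove base points, and prove the main result. Threefolds are treated in \S\ref{sec:three}. Two technical proofs are postponed to the appendices.

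\begin{remark}
The part of $\Ext^1$ used in \S\ref{sec:NF} is modelled on the cohomology group behind Katz's index of rigidity, which is invariant under Fourier transform \cite{Ka,BE}. The derivation $\xi$ used there is a relative of the Hamiltonian double derivations of \cite{CBEG}. Bimodule duality was applied to skew fields, for a different purpose, in \cite{LT}. Our rigidity results do not cover translations of finite order, singular curves $E$, or minimal algebras of degree at least four.
\end{remark}

\section{Elliptic algebras}\label{sec:elliptic}

\subsection{Definitions}
Modules are right modules unless stated otherwise. Let $E$ be a smooth, projective, geometrically connected curve of genus one over a field $F$. Let $\tau$ be the translation by an $F$-point $[\tau]$ of infinite order of its Jacobian. Put $K=F(E)$ and $Q=K[t,t^{-1};\tau]$, where $tf=(f\circ\tau)t$. For a divisor $H$ of degree $d>0$ define $H_n$ by $H_0=0$ and $H_{n+1}=H_n+\tau^{-n}H$. Put $\Lscr_n=\Oscr(H_n)$ and
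\[
B=B(H)=\bigoplus_n H^0(E,\Lscr_n)t^n\subset Q .
\]
We use the following standard facts.
\begin{itemize}
\item $B$ is noetherian, and $\Gamma_*(\Fscr)=\bigoplus_{n\in\mathbb Z}H^0(\Fscr\otimes\Lscr_n)$ induces an equivalence $\Qcoh(E)\cong\QGr(B)$ \cite{AV}. We write $\Fscr(j)$ for the shift. If $\Fscr$ is a coherent torsion sheaf, then $\Fscr(j)\cong\tau^j_*\Fscr$, and a homogeneous $b\in B$ maps $\Gamma_*(\Fscr)_n$ bijectively to $\Gamma_*(\Fscr)_{n+\deg b}$ exactly when it has no zero on the support of $\Fscr(n)$.
\item $B$ is AS-Gorenstein of dimension two \cite{Ye,Le}. In particular $\Ext^i_B(N,B)$ is finite dimensional for $i\geq2$ and $N$ finitely generated and graded.
\end{itemize}

\begin{definition}
An \emph{elliptic algebra} of degree $d$ is an $F$-algebra $R$ with an exhaustive filtration $F=R_{\le0}\subset R_{\le1}\subset\cdots$ such that $\gr R\cong B(H)$, for some $E,\tau,H$ as above.
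\end{definition}

In \cite{RSS1} this name is used for the Rees algebra $T=\bigoplus R_{\le n}\zeta^n$. The ring $R$ is a noetherian domain, and we call $D=\Frac(R)$ its function field. The filtration defines a homomorphism $\deg:D^*\to\mathbb Z$ and a filtration on $D$ with $\gr D=Q$. We write $\bar a\in Q$ for the symbol of $a$. The centre of $Q$ is $F$, and hence so is the centre of $D$. The algebra $R^{\op}$ is elliptic with translation $\tau^{-1}$, and $R_L=R\otimes_FL$ is elliptic for every field extension $L$.

\subsection{Curve modules}
If $M$ is a finitely generated $R$-module with a good filtration, we write $M|_E$ for the sheaf corresponding to $\gr M$. A \emph{curve module} is a finitely generated torsion module. In that case $M|_E$ is a torsion sheaf, and $\ell(M)=h^0(M|_E)$ satisfies $\dim M_{\le n}=\ell(M)n+\text{const}$ for $n\gg0$. So $\ell$ is additive and does not depend on the filtration.

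\begin{lemma}\label{lem:index}
Let $M$ be a curve module and $0\ne a\in R$. Then $a$ acts on $M$ with finite dimensional kernel and cokernel, and $\dim\operatorname{coker}-\dim\ker=\ell(M)\deg a$. Nonzero ideals of $R$, and nonzero graded ideals of $B$, have finite codimension.
\end{lemma}
\begin{proof}
As $\tau$ has no finite orbits, $\bar a$ acts bijectively in large degrees of $\gr M$. So $a:M/M_{\le n}\to M/M_{\le n+\deg a}$ is bijective for $n\gg0$, which gives the first claim. For the second, take $a$ in the ideal and let it act on the quotient ring.
\end{proof}

\begin{lemma}\label{lem:conc}
Every curve module $M$ has a good filtration for which the support of $M|_E$ meets each $\tau$-orbit of closed points at most once.
\end{lemma}
\begin{proof}
Suppose $M|_E=\Fscr\oplus\Fscr'$ with disjoint supports. The kernels of the maps $M_{\le n}\to\Gamma_*(\Fscr')_n$ form a good filtration whose sheaf is an extension of $\Fscr$ by $\Fscr'(-1)$. Repeating this merges the points lying in one orbit.
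\end{proof}

A \emph{formal module with boundary} $\Fscr$, a coherent torsion sheaf, is an $R$-module $P$ with an exhaustive, separated and complete $\mathbb Z$-filtration such that $\gr P\cong\Gamma_*(\Fscr)$.

\begin{lemma}\label{lem:formal}
Formal modules $P$ with any given boundary $\Fscr$ exist. For a curve module $M$ with a good filtration,
\[
\dim\Ext^1_R(M,P)\le\sum_{j\in\mathbb Z}\dim\Ext^1_E(M|_E,\Fscr(j)).
\]
If the terms with $j\neq0$ vanish, then every map $M|_E\to\Fscr$ is induced by a filtered map $M\to P$.
\end{lemma}
\begin{proof}
Torsion sheaves have no higher cohomology. So for any graded $B$-module $N$ with sheaf $\widetilde N$,
\begin{equation}\label{eq:ext}
\Ext^i_B(N,\Gamma_*\Fscr)_j=\Ext^i_E(\widetilde N,\Fscr(j)).
\end{equation}
The successive obstructions to lifting $\Gamma_*\Fscr$ to graded $T/\zeta^r$-modules, flat over $F[\zeta]/\zeta^r$, therefore lie in the groups $\Ext^2_E(\Fscr,\Fscr(j))=0$. Taking the degreewise inverse limit and setting $\zeta=1$ gives $P$.

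Next apply $\Hom_R(-,P)$ to a filtered free resolution of $M$ with terms of finite rank. The result is a complete filtered complex, and the cohomology of its associated graded complex is given by \eqref{eq:ext}. The remaining claims follow by successive approximation.
\end{proof}

\subsection{Duality}
We write $H^i(R,-)$ for Hochschild cohomology. Recall that $H^1$ consists of derivations modulo inner ones, and that $\Ext^1_R(M,N)=H^1(R,\Hom_F(M,N))$. The following is a case of Van den Bergh duality \cite{VdB2}.

\begin{lemma}\label{lem:vdb}
There is an automorphism $\nu$ of $R$ with the following property. For every field extension $L$, every left $R_L$-module $V$ and every right $R_L$-module $W$, both of finite flat dimension,
\[
H^1(R_L,V\otimes_LW)\cong\Tor_1^{R_L}(W^\nu,V).
\]
\end{lemma}
\begin{proof}
Since $\gr R$ is noetherian and AS-Gorenstein of dimension two, $\Ext^i_{R^e}(R,R^e)$ is zero for $i\ne2$ and is a twisted bimodule $R^\nu$ for $i=2$; see \cite[Proposition 6.18]{YZ} and \cite[Proposition 8.4]{VdB1}. Lifting the minimal bimodule resolution of $B$ gives a resolution of $R$ by free bimodules of finite rank. So these groups commute with field extension, and the Hochschild cochain complex of $V\otimes W$ is quasi-isomorphic to $(W\otimes^{\mathbf L}_{R_L}R_L^\nu\otimes^{\mathbf L}_{R_L}V)[-2]$.
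\end{proof}

We also need the completion of a curve module along $E$. A star denotes the linear dual.

\begin{proposition}\label{prp:hat}
There is an $R$-bimodule $\omega$, free of rank one on each side and compatible with field extension, with the following property. Let $M$ be a curve module of projective dimension one with a good filtration, and put $M^\sharp=\Ext^1_R(M,\omega)$. Then there is an exact sequence
\[
0\to M\to\widehat M\to(M^\sharp)^*\to0
\]
in which $\widehat M$ is a formal module with boundary $M|_E$. Its class is represented by a derivation $\xi:R\to M^\sharp\otimes_FM\subset\Hom_F((M^\sharp)^*,M)$.
\end{proposition}
\begin{proof}
See Appendix \ref{app:hat}.
\end{proof}

\section{Minimal elliptic algebras}\label{sec:minimal}

\begin{definition}
An elliptic algebra $R$ is \emph{minimal} if it has finite global dimension and $K_0(R)\otimes\mathbb Q=\mathbb Q$.
\end{definition}

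For the complement of a smooth anticanonical curve in a commutative del Pezzo surface, the condition on $K_0$ says that the Picard rank is one. If $R$ is minimal, so is $R^{\op}$. So is $R_{F(u)}$, since it is a central localization of $R[u]$ and $K_0(R[u])=K_0(R)$.

The next lemma adapts the determinant arguments of \cite{ATV2}.

\begin{lemma}\label{lem:period}
Let $R$ be minimal. Let $M$ be a module of rank $r$ with a good filtration such that $\dim M_{\le n}=r\dim R_{\le n}-c$ for $n\gg0$. Then $\det(M|_E)+c[\tau]$ is a torsion class in the geometric Picard group of $E$.
\end{lemma}
\begin{proof}
The category of $R$-modules is the quotient of the category of graded $T$-modules by the $\zeta$-torsion ones. The class $[M]-r[R]$ is torsion. So the Rees module $\widetilde M$ satisfies $N([\widetilde M]-r[T])=[G]$, for some $N>0$ and some virtual graded $B$-module $G$. As $\dim G_n=-Nc$ for $n\gg0$, the class of $G$ in $K_0(E)$ is a combination of points of total degree $-Nc$. Applying $-\otimes^{\mathbf L}_TB$ gives $N([\gr M]-r[B])=[G]-[G(-1)]$. Taking determinants gives $N\det(M|_E)=-Nc[\tau]$.
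\end{proof}

\begin{proposition}\label{prp:minimal}
Let $R$ be minimal of degree $d$, with function field $D$.
\begin{enumerate}
\item $R$ is simple and hereditary, and curve modules have finite length.
\item For curve modules $M,N$ the spaces $\Hom(M,N)$ and $\Ext^1(M,N)$ are finite dimensional, and
\[
\dim\Ext^1_R(M,N)-\dim\Hom_R(M,N)=\ell(M)\ell(N)/d .
\]
If $d\le3$, then $d$ divides $\ell(M)$.
\item Every elliptic $F$-algebra $R'\subset D$ with $\Frac(R')=D$ defines the same degree function on $D$. Hence $\gr R'=B(H')\subset Q$ for a divisor $H'$ on $E$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{lem:period} with $r=0$, there are no nonzero finite dimensional modules on either side. So $R$ is simple by Lemma \ref{lem:index}, and $\ell(M)>0$ for every nonzero curve module. For $M$ finitely generated and $i\ge2$, the module $\Ext^i_R(M,R)$ is finite dimensional because $\Ext^i_B(\gr M,B)$ is. It is therefore zero. As the global dimension is finite, it is at most one.

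(2) For $M=R/aR$ we have $\ell(M)=d\deg a$, and the formula is Lemma \ref{lem:index}. Every curve module is a quotient of a finite sum of such modules, which gives finite dimensionality. The localization sequence
\[
D^*\to K_0(\text{curve modules})\to K_0(R)\to K_0(D)
\]
shows that the classes of the $R/aR$ span the second group rationally. So the formula holds in general. Taking $N=M$ shows that $d$ divides $\ell(M)^2$, and $d\le3$ is squarefree.

(3) This is a valuation argument in the style of \cite{Ar}. Let $\deg'$ be the degree function of $R'$. Choose $a_i\in R$ of positive degrees, finite in number, whose symbols generate $B$. Put $\kappa=\max\deg'a_i/\deg a_i$. If $\kappa\le0$, then $R$ maps to the commutative residue field of $\deg'$, contradicting (1). So $\kappa>0$, and $\deg'\le\kappa\deg$ on $R$. The symbols of the elements for which this inequality is strict span a graded ideal of $B$. If $a_i$ attains the maximum, this ideal contains no power of $\bar a_i$. By Lemma \ref{lem:index} it is zero. Thus $\deg'=\kappa\deg$, and $\kappa=1$ because both functions have image $\mathbb Z$.
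\end{proof}

By (1), the functor $M\mapsto M^\vee=\Ext^1_R(M,R)$ is an exact duality between right and left curve modules. For a left module $V$ we have
\begin{equation}\label{eq:tor}
\Tor_1^R(M,V)=\Hom_R(M^\vee,V).
\end{equation}

\section{Pencils and the Noether--Fano inequality}\label{sec:NF}

From here until the end of \S\ref{sec:GB}, $R$ is a minimal elliptic algebra of degree $d$, and $R'$ is an elliptic algebra of degree $d'$ with the same function field $D$.

\subsection{The generic member of a pencil}
For a field extension $L$, the ring $D_L=D\otimes_FL$ is an Ore localization of both $R_L$ and $R'_L$. We call a module over either ring \emph{fixed} if this localization kills it. We call a closed point of $E_L$ fixed if it lies over a closed point of $E$.

Choose $a,b\in R'$ of degree two whose symbols have no common zero, and put $x=ba^{-1}$. Then $\bar x\in K$ is a rational function of degree $2d'$. Let $S$ be the $D_{F(u)}$-module $D$ on which $u$ acts as left multiplication by $x$. Nonzero elements of $F(x)$ have degree zero, so the degree filtration on $S$ is $F(u)$-linear. We have
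\[
\gr S=Q=\Gamma_*(\Oscr_Z),
\]
where $Z\subset E_{F(u)}$ is the zero scheme of $u\bar a-\bar b$. It is a closed point of degree $2d'$ which is not fixed.

The generic member of the pencil has an incarnation on each model. For $R'$ it is $M'=F(x)R'\subset S$. The surjection
\begin{equation}\label{eq:M'}
R'_{F(u)}/(ua-b)R'_{F(u)}\to M'
\end{equation}
is injective on associated graded modules, so it is an isomorphism. Thus the degree filtration on $M'$ is good, and $M'|_E=\Oscr_Z$.

As an $R_{F(u)}$-module, $S$ is torsion, and any two nonzero submodules meet. So it has a unique simple submodule $M$, which lies in every nonzero submodule. Both $M$ and $M'$ localize to $S$, so $S/M$ and $S/M'$ are fixed.

\begin{definition}
The \emph{degree of the pencil on $R$} is the number $m=\ell(M)/d$.
\end{definition}

Filter $M$ as in Lemma \ref{lem:conc}. The leading term of the inclusion $M\subset S$ is a nonzero map $M|_E\to\Oscr_Z(j)$ for some $j$. The fixed points $p$ in the support of $M|_E$ will be called \emph{base points}, and regarded as closed points of $E$. Let $\ell_p$ be the dimension over $F(u)$ of the stalk at $p$, and let the \emph{multiplicity} $\mu_p$ be its minimal number of generators. Then
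\begin{equation}\label{eq:linear}
\sum_p\mu_p\deg p\le\sum_p\ell_p\le md-2d' .
\end{equation}

The goal of this section is the following result.

\begin{theorem}\label{thm:NF}
If $m>2$, then there is a base point $p$ with $\mu_p>m$.
\end{theorem}

\subsection{Intersecting two members}
Let $L=F(u,v)$. Write $S_u,M_u,M'_u$ for the extensions of $S,M,M'$ along $F(u)\subset L$. Write $S_v,M_v,M'_v$ for their extensions along $u\mapsto v$. Put
\[
I=\ker\bigl(\Ext^1_{R_L}(M_v,M_u)\to\Ext^1_{R_L}(M_v,\widehat M_u)\bigr).
\]
One should think of $\dim I$ as the number of intersections of two members away from the base points.

\begin{proposition}\label{prp:key}
$\dim_LI\le\dim_L\Ext^1_{R'_L}(M'_v,M'_u)=4d'$.
\end{proposition}
\begin{proof}
By \eqref{eq:M'} the second space is the cokernel of $va-b$ on $M'_u$. This element acts injectively, because its symbol has no zero on the orbit of $Z$. Lemma \ref{lem:index} gives the dimension $4d'$. We compare the two spaces inside
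\[
\Ext^1_{R_L}(M_v,S_u)=\Ext^1_{D_L}(S_v,S_u)=\Ext^1_{R'_L}(M'_v,S_u).
\]

\step{1} The division algebra $\End(M)$ is finite dimensional over $F(u)$, so it remains a division algebra over $L$. Hence $M_u$ and $M_v$ are simple, and they are not fixed. The same then holds for $M_v^\vee$ and $M_u^\sharp$, since $\Ext$ commutes with localization. A simple module which is not fixed embeds in its localization, and has no nonzero map to a fixed module. Put $S^\sharp=D_L\otimes_{R_L}M_u^\sharp$. We obtain $\Hom(M_v,S_u/M_u)=0$ and, by \eqref{eq:tor}, $\Tor_1(M_v,S^\sharp/M_u^\sharp)=0$. So the following maps are injective:
\begin{align}
\Ext^1_{R_L}(M_v,M_u)&\to\Ext^1_{D_L}(S_v,S_u),\label{eq:inj1}\\
M_v\otimes_{R_L}M_u^\sharp&\to S_v\otimes_{D_L}S^\sharp.\label{eq:inj2}
\end{align}

\step{2} The derivation $\xi$ attached to $M_u$ by Proposition \ref{prp:hat} extends uniquely to a derivation $\xi:D_L\to S^\sharp\otimes_LS_u$. The modules $S^\sharp$ and $S_u$ have projective dimension one over $D_L$, and $M_u'$ has projective dimension one over $R'_L$. So Lemma \ref{lem:vdb} applies to $R'$ and gives
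\[
H^1\bigl(R'_L,S^\sharp\otimes_L(S_u/M'_u)\bigr)\cong\Tor_1^{R'_L}\bigl((S_u/M'_u)^\nu,S^\sharp\bigr).
\]
This vanishes, because $(S_u/M'_u)^\nu$ is fixed and $S^\sharp$ is a $D_L$-module. Hence $\xi$ differs by an inner derivation from a derivation $\xi'$ with $\xi'(R'_L)\subset S^\sharp\otimes M'_u$.

\step{3} Let $\eta\in I$. Then $\eta$ is the pullback of the extension in Proposition \ref{prp:hat} along a map $M_v\to(M_u^\sharp)^*$. Such a map is a linear form on $M_v\otimes_{R_L}M_u^\sharp$. By \eqref{eq:inj2} it extends to a linear form $\lambda$ on $S_v\otimes_{D_L}S^\sharp$. This gives a map of $D_L$-bimodules
\[
\lambda_*:S^\sharp\otimes_LS_u\to\Hom_L(S_v,S_u),\qquad f\otimes s\mapsto\lambda(-\otimes f)s .
\]
Restricting to $R_L$ and $M_v$ shows that $\lambda_*\xi$ represents the image of $\eta$ under \eqref{eq:inj1}. The same class is represented by $\lambda_*\xi'$, whose restriction to $R'_L$ and $M'_v$ takes values in $\Hom_L(M'_v,M'_u)$. So \eqref{eq:inj1} embeds $I$ in the image of $\Ext^1_{R'_L}(M'_v,M'_u)$.
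\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NF}]
A geometric point in the supports of both $M_v|_E$ and $M_u|_E(j)$ is algebraic over $F(v)$ and over $F(u)$, hence over $F$. So it lies over a base point, and $j=0$ by our choice of filtration. At a base point $p$ the stalk of $M_v|_E$ has a presentation by a square matrix of size $\mu_p$. Lemma \ref{lem:formal} therefore gives
\[
\dim\Ext^1(M_v,\widehat M_u)\le\sum_p\mu_p\ell_p .
\]
On the other hand $\dim\Ext^1(M_v,M_u)\ge m^2d$ by Proposition \ref{prp:minimal}(2). If $\mu_p\le m$ for all $p$, then Proposition \ref{prp:key} and \eqref{eq:linear} give
\[
4d'\ge m^2d-m(md-2d')=2md',
\]
so $m\le2$.
\end{proof}

\section{Pencils without base points}\label{sec:nobase}

\begin{proposition}\label{prp:inner}
Assume that $d'=d\le3$ and $m=2$. Then $R'=z^{-1}Rz$ for some $z\in D^*$.
\end{proposition}

Under these assumptions $\ell(M)=\deg Z$, so the map $M|_E\to\Oscr_Z(j)$ is an isomorphism. Hence the degree filtration on $M$ is good, and $\gr_nM=\gr_nS$ for $n\gg0$. The same holds for $M'$. We use these filtrations in this section. We first compare $M$ with $M'$.

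\begin{lemma}\label{lem:comm}
$M\cap M'$ has finite codimension in $M$ and in $M'$.
\end{lemma}
\begin{proof}
We show that the natural map $\theta:M'\to S/M$ has finite rank. The argument does not use minimality, so the other statement follows by symmetry.

Let $a_i\in R$ be as in the proof of Proposition \ref{prp:minimal}(3). Choose $0\ne c\in R'$ with $ca_i\in R'$ for all $i$, and put $W=M'c$. Then $Wa_i\subset M'$, and $\theta(wa_i)=\theta(w)a_i$ for $w\in W$. Choose $n_0\geq0$ with $\gr_nW=\gr_nS$ for $n\ge n_0$. Choose $n_1$ such that $\gr_{\ge n_0}S$ is generated over $B_{F(u)}$ in degrees at most $n_1$.

Let $N\subset S/M$ be the submodule generated by $N_{\le0}=\theta(M'_{\le n_1})$, filtered by $N_{\le n}=N_{\le0}R_{\le n}$. Induction on $n$ gives $\theta(M'_{\le n})\subset N_{\le n}$ for $n\ge0$. Since $N_{\le0}$ is killed by a nonzero element of $R$, the sheaf $N|_E$ is supported at fixed points.

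Choose $n_2\ge n_0$ such that $\gr_nN=\Gamma_*(N|_E)_n$ for $n>n_2$. We claim that
\[
\theta(M'_{\le n})\subset N_{\le\max(n-j,\,n_2)}\qquad\text{for all $n$ and all $j\ge0$.}
\]
This holds for $j=0$. If it holds for $j$, then $\theta$ induces maps $\gr_nS\to\gr_{n-j}N$ for $n>n_2+j$. They commute with the $\bar a_i$, as one sees on representatives in $W$. So they come from a map $\Oscr_Z\to N|_E(-j)$, which is zero because $Z$ is not fixed. This proves the claim for $j+1$. Hence $\theta(M')\subset N_{\le n_2}$.
\end{proof}

\begin{lemma}\label{lem:order}
If $r\in D$ and $Mr\subset M$, then $r\in R$.
\end{lemma}
\begin{proof}
Put $V=R+Rr$. The map $M\otimes_RV\to M\otimes_RD=S$ is injective by \eqref{eq:tor}, since $(D/V)_{F(u)}$ is fixed and $M^\vee$ is simple and not fixed. Its image is $M$, so $M\otimes_R(V/R)=0$. This space is $\Ext^1((V/R)_{F(u)}^\vee,M)$. By Proposition \ref{prp:minimal}(2) it vanishes only if $V=R$.
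\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:inner}]
\step{1} Put $J=\{r\in D\mid Mr\subset M'\}$, an $(R,R')$-bimodule. Since $S/M'$ is fixed, Lemma \ref{lem:comm} shows that $J$ contains a nonzero element of $R'$. In the same way $M'c\subset M$ for some $0\ne c\in R$. Lemma \ref{lem:order} gives $J\subset Rc^{-1}$. So $\gr J$ is a finitely generated left $B$-submodule of $Q$. Hence there are divisors $G_n$, $n\in\mathbb Z$, with
\[
G_{n+1}=H+\tau^{-1}G_n,\qquad\gr_nJ\subset H^0(\Oscr(G_n))t^n,
\]
and the inclusion is an equality for $n\gg0$.

\step{2} The divisor $H''=\tau^n(G_{n+1}-G_n)$ has degree $d$ and does not depend on $n$. If $Jr\subset J$, then $\bar r\in B(H'')$. So the ring $R''=\{r\in D\mid Jr\subset J\}$ satisfies $B(H')\subset\gr R''\subset B(H'')$. The outer terms have the same Hilbert series, so $R'=R''$ and $H'=H''$. As $R$ is simple and hereditary, $J$ is a progenerator. Thus $R'$ is Morita equivalent to $R$, and it is minimal.

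\step{3} If $y\in J$ has degree $n$, then $J/Ry$ is a left curve module with $\ell=\deg G_n$. By Proposition \ref{prp:minimal}(2) this is a multiple of $d$. So $\deg G_i=0$ for some $i$, and there is an integer $c_0$ with
\[
\dim J_{\le i+n}=\dim R_{\le n}-c_0=\dim R'_{\le n}-c_0\qquad(n\gg0).
\]
Shift the filtration of $J$ by $i$. It is good on both sides, and on both sides the associated sheaf is $\Oscr(G_i)$, because classes of degree zero are translation invariant. Apply Lemma \ref{lem:period} to $J$ over $R'$ and over $R^{\op}$. It shows that $G_i+c_0[\tau]$ and $G_i-c_0[\tau]$ are both torsion. Hence $c_0=0$.

Since $\dim\gr_{i+n}J\le\dim B_n$ for all $n$, equality holds throughout. So $J$ contains an element $z$ of degree $i$, and counting dimensions gives $Rz=J=zR'$.
\end{proof}

\section{Geiser and Bertini involutions}\label{sec:GB}

\subsection{The involutions}
For a divisor $G$ of degree one or two put $w=2/\deg G$. Let $\rho_G$ be the reflection of $E$ defined by $q+\rho_G(q)\sim wG$.

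\begin{theorem}\label{thm:iota}
Let $Y$ be an elliptic algebra with $\gr Y=B(G)$ and $\deg G\le2$. There is a unique anti-automorphism $\iota$ of $Y$ which is the identity on $Y_{\le w}$, and it is a filtered involution. If $f\in\Frac(Y)$ has degree $n$, then the poles of $\overline{\iota(f)}$, as a rational section of $\Lscr_n$, are the images under $\rho_G\tau^{n-1}$ of the poles of $\bar f$.
\end{theorem}
\begin{proof}
See Appendix \ref{app:iota}.
\end{proof}

\begin{definition}
Let $Y\subset R$ be an elliptic algebra with $\Frac(Y)=D$. If $Y$ has degree two, respectively one, the extension of $\iota$ to $D$ is called a \emph{Geiser}, respectively \emph{Bertini}, \emph{involution} of $R$.
\end{definition}

Note that $\iota(R)\cong R^{\op}$ is again minimal of degree $d$. The subalgebras $Y$ that we use are blowups. They are a variant of those in \cite{VdB3,Ro,RSS1}, in a form which allows degree one and non-closed fields.

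Let $p$ be a closed point of degree $e\le2$ with $e<d$. Let $F'$ be its residue field and $p_1,\dots,p_e\in E(F')$ the points above it. Take a formal $R_{F'}$-module with boundary $\Oscr_{p_1}$, and let $P$ be its restriction to $R$. Then $P$ has boundary $\Oscr_p$, and $P\otimes_FF'=\bigoplus P_i$ where $P_i$ has boundary $\Oscr_{p_i}$. If $e=2$, then $p_1$ and $p_2$ lie in different orbits: the relation $p_2=\tau^jp_1$ would imply $p_1=\tau^jp_2$ by conjugation.

Put $\Lambda_i=(P_i)_{\le0}$ and let $\Lambda_i^*$ be its continuous dual. Then $V_i=\Lambda_i^*\otimes(P_i/\Lambda_i)$ is the space of linear maps $\Lambda_i\to P_i/\Lambda_i$ which raise degrees by a bounded amount. We filter it by this amount, so that $\dim(V_i)_{\le n}=n(n+1)/2$.

\begin{lemma}\label{lem:blowup}
The ring $Y=\{r\in R\mid P_{\le0}r\subset P_{\le0}\}$ is elliptic, with $\gr Y=B(H-p)$ and $\Frac(Y)=D$. The action of $R$ induces an isomorphism of filtered $Y$-bimodules $(R/Y)_{F'}\cong\bigoplus V_i$.
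\end{lemma}
\begin{proof}
The map is injective, so $\dim Y_{\le n}\ge1+(d-e)n(n+1)/2$. The symbol of an element of $Y$ of degree $n$ kills $\gr_{-j}P$ for $0\le j<n$, so it vanishes at the points $\tau^{-j}p$. Hence $\gr Y\subset B(H-p)$, which gives the opposite inequality. This proves the statements about $\gr Y$ and $R/Y$. Cyclic submodules of $R/Y$ have at most linear growth, so $R/Y$ is a torsion $Y$-module and $\Frac(Y)=D$.
\end{proof}

\subsection{Lowering the degree of a pencil}

\begin{proposition}\label{prp:untwist}
Assume that $d\le3$ and $m>2$. Then there is a Geiser or Bertini involution $\iota$ of $R$ such that the pencil has degree less than $m$ on $\iota(R)$.
\end{proposition}
\begin{proof}
\step{1} By Theorem \ref{thm:NF} there is a base point $p$ of multiplicity $\mu>m$. By \eqref{eq:linear} its degree $e$ is less than $d$. Put $w=2/(d-e)$ and take $P$ as above. Let $\widehat P$ be the completion of $P\otimes F(u)$. By Lemma \ref{lem:formal} a surjection $M|_E\to\Oscr_p^{\mu}$ lifts to a filtered map $\varphi:M\to\widehat P^{\mu}$.

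Shifting the filtrations of $M$ and $P$ by $j$ replaces $p$ by $\tau^jp$. Taking $j\gg0$ we may assume the following, where $\rho=\rho_{H-p}$.
\begin{enumerate}[(a)]
\item $\gr_n\varphi$ is surjective for all $n\ge0$.
\item $\rho\tau^{n-1}(p_i)\ne p_i$ for all $i$ and $-1\le n\le4$.
\end{enumerate}
Indeed, equality in (b) means that the class of $p_i+\tau^{n-1}p_i-w(H-p)$ vanishes, and the shift changes this class by $(2+we)j[\tau]$. Let $Y$ be as in Lemma \ref{lem:blowup} and let $\iota$ be its involution. In the next two steps we extend scalars to $F'$.

\step{2} Let $\varepsilon\otimes\epsilon$ span $(V_i)_{\le1}$. So $\varepsilon$ is a nonzero linear form on $\gr_0P_i$, and $\epsilon$ spans $\gr_1P_i$. Let $z_i\in R_{\le1}$ have image $\varepsilon\otimes\epsilon$ in $\bigoplus V_j$.

We claim that $\epsilon Y=P_i/\Lambda_i$ and $Y\varepsilon=\Lambda_i^*$. It suffices to show, for $n\geq1$, that the sections in $B(H-p)_n\subset B_n$ do not all vanish at $\tau p_i$, nor at $\tau^{-n}p_i$. Their common zeros are the points $\tau^{-j}p$ with $0\le j<n$, together with the point $o\sim H-p$ when $n=d-e=1$. The point $o$ is fixed by $\rho$. So $o=\tau p_i$ and $o=\tau^{-1}p_i$ are excluded by the cases $n=3$ and $n=-1$ of (b). This proves the claim, and it follows that
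\begin{equation}\label{eq:gen}
R=Y+\sum_iYz_iY .
\end{equation}
Moreover $(Yz_i+Y)/Y\cong\Lambda_i^*$ is a left curve module over $Y$ with $\ell=1$.

\step{3} We have $\dim Y_{\le w}=w+2$ and $\dim\epsilon Y_{\le w}\le w+1$. So there is $0\ne s_i\in Y_{\le w}$ with $z_is_i\in Y$. Since $\iota(s_i)=s_i$, also $s_i\iota(z_i)\in Y$. We claim that
\begin{equation}\label{eq:norm}
f=z_is_i\iota(z_i)\in Y .
\end{equation}
Note that $\iota(f)=f$, and that the image of $f$ in $\bigoplus V_j$ is $\varepsilon\otimes\epsilon s_i\iota(z_i)$. Suppose this image is nonzero, of degree $n$. Then $1\le n\le w+2\le4$. Choose $f_0\in R_{\le n}$ with $f-f_0\in Y$. The symbol $\bar f_0$ does not vanish at $p_i$, but it vanishes at all other points of the divisors $\tau^{-j}p$, $0\le j<n$. So as a rational section of $\Oscr((H-p)_n)$ it has a single pole, at $p_i$. Since $f_0-\iota(f_0)\in Y_{\le n}$, the same is true of $\overline{\iota(f_0)}$. By Theorem \ref{thm:iota} this contradicts (b).

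\step{4} Let $N=M_{\le0}Y$, a module over $Y_{F(u)}$. The space $M_{\le0}Y_{\le n}$ lies in the kernel of $M_{\le n}\to(\widehat P_{\le n}/\widehat P_{\le0})^\mu$, and this map is surjective by (a). So $N$ is a curve module with
\[
\ell(N)\le md-e\mu<m(d-e).
\]
We estimate $N^+=N\iota(R)$, again extending scalars to $F'$ to compute dimensions. Applying $\varphi$ and using (a) for $n=0$ shows that $(N+Nz_i)/N$ has dimension at least $\mu$. The element $s_i$ acts injectively on $S$. By Lemma \ref{lem:index}, $Ns_i$ therefore has codimension at most $w\ell(N)<2m$ in $N$. Hence
\[
N_i=(N+Nz_i)s_i\subset N
\]
has codimension less than $2m-\mu<m$. By Step 3 we have $N_i\iota(z_i)\subset N$.

So $(N+N\iota(z_i)Y)/N$ is generated by fewer than $m$ elements of the form $y\iota(z_i)$ with $y\in N$. Each of them generates a quotient of $(\iota(z_i)Y+Y)/Y$, which has $\ell=1$ by Step 2. Applying $\iota$ to \eqref{eq:gen}, we conclude that $N^+$ is a curve module over $Y_{F(u)}$ with
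\[
\ell(N^+)<m(d-e)+em=md .
\]
By Lemma \ref{lem:index}, applied to an element of $Y$ of positive degree, $\ell(N^+)$ is the same over $Y$ and over $\iota(R)$. Finally $N^+$ contains the simple $\iota(R)_{F(u)}$-submodule of $S$, which therefore has $\ell<md$.
\end{proof}

\subsection{Birational rigidity}

\begin{theorem}\label{thm:main}
Let $R$ be a minimal elliptic $F$-algebra of degree $d\le3$ with function field $D$. Let $R'\subset D$ be an elliptic $F$-algebra of degree $d'$ with $\Frac(R')=D$.
\begin{enumerate}
\item $d'\le d$, with equality if and only if $R'$ is minimal.
\item If $d'=d$, then $R'=z\gamma(R)z^{-1}$, where $z\in D^*$ and $\gamma$ is a composition of Geiser and Bertini involutions of $R$. In particular $R'$ is isomorphic to $R$ or $R^{\op}$ as a filtered algebra.
\item If $d=1$, then $\Out_F(D)\cong\Aut_F(R)$, and this group is finite.
\end{enumerate}
\end{theorem}
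\begin{proof}
Among the compositions $\gamma$, choose one for which the degree $m$ of the pencil on $\gamma(R)$ is smallest. If $\iota$ is a Geiser or Bertini involution of $\gamma(R)$, then $\gamma^{-1}\iota\gamma$ is one of $R$, by the uniqueness in Theorem \ref{thm:iota}. So $\iota\gamma$ is again such a composition, and Proposition \ref{prp:untwist} gives $m\le2$. By \eqref{eq:linear} we get $2d'\le md\le2d$.

If $d'=d$, then $m=2$ and Proposition \ref{prp:inner} gives (2). In particular $R'$ is minimal. Conversely, if $R'$ is minimal, then since $d'\le3$ we may exchange $R$ and $R'$ to get $d\le d'$.

Let $d=1$. An elliptic subalgebra of $R$ with function field $D$ equals $R$, by comparing Hilbert series. So $\gamma(R)=R$, and (2) shows that $\Aut_F(R)\to\Out_F(D)$ is surjective. If $zRz^{-1}=R$, then $R\cap Rz^{\pm1}$ are nonzero ideals of the simple ring $R$. Thus $z$ is a unit of $R$, hence a scalar, and the map is injective.

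Automorphisms of $R$ are filtered by Proposition \ref{prp:minimal}(3). So they are the points of a linear algebraic group, whose Lie algebra consists of the derivations not raising degrees. By Lemma \ref{lem:HH}, the leading term of a nonzero such derivation is a nonzero multiple of the Euler derivation. Its eigenspaces would make $R$ connected graded, contradicting simplicity. So the group is finite.
\end{proof}

Applying (2) to the image of $R$ gives a description of all birational self-maps.

\begin{corollary}
For $R$ as in Theorem \ref{thm:main}, the group of $F$-linear automorphisms and anti-automorphisms of $D$ is generated by those preserving $R$, the inner automorphisms, and the Geiser and Bertini involutions.
\end{corollary}

\section{Noncommutative threefolds}\label{sec:three}

Let $A$ be a three dimensional Sklyanin algebra over $k$, with $g$ and $h$ as in the introduction. It is a noetherian domain of global dimension three, generated in degree one with relations of degree $h-1$ \cite{AS,ATV1,ATV2}. A \emph{filtered deformation} of $A$ is a positively filtered $k$-algebra $U$ with $\gr U\cong A$.

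\begin{theorem}\label{thm:U}
Let $U$ and $U'$ be filtered deformations of three dimensional Sklyanin algebras. Then $\Frac(U)\cong\Frac(U')$ over $k$ if and only if $U'$ is isomorphic to $U$ or $U^{\op}$ as a filtered algebra.
\end{theorem}

We first pass from $U$ to a surface. For generic parameters, the central element in the next lemma was found by Etingof and Ginzburg \cite{EG}.

\begin{lemma}\label{lem:fibre}
There is a central element $\Psi\in U$ with symbol $g$. The algebra $R=U\otimes_{k[\Psi]}k(\Psi)$ is a minimal elliptic algebra of degree $d$ over $F=k(\Psi)$.
\end{lemma}
\begin{proof}
We first show that a derivation $\delta$ of $A$ of degree $i<h$ with $\delta(g)=0$ is inner. It induces a derivation of $B$. By Lemma \ref{lem:HH} we can write
\[
\delta=\ad(s)+\lambda\,\mathrm{Eu}+g\delta_1,
\]
where $s\in A_i$, $\mathrm{Eu}$ is the Euler derivation, $\lambda=0$ unless $i=0$, and $\delta_1$ is a derivation of degree $i-h$. If $i\le0$, then $\delta_1$ kills the generators for degree reasons, and $\delta(g)=0$ forces $\lambda=0$. So $\delta=0$. If $0<i<h$, then $\delta_1(g)=0$, and $\delta_1=0$ by the previous case.

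Now let $\Psi$ be any lift of $g$. If $\ad\Psi\ne0$, its leading term is such a derivation, say $\ad(s)$. Subtracting a lift of $s$ from $\Psi$ lowers the degree of $\ad\Psi$. After finitely many steps $\Psi$ is central.

We have $R=U_F/(\Psi\otimes1-1\otimes\Psi)$, so $\gr R=(A/gA)_F$. Lifting resolutions from $A$ shows that every finitely generated $U$-module has a finite free resolution of length at most three. The same then holds for the central localization $R$, which is therefore minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:U}]
Identify $\Frac(U)$ with $\Frac(U')$ by an isomorphism. Comparing centres gives $F=k(\Psi)=k(\Psi')$. So $R$ and $R'$ are minimal elliptic $F$-algebras with the same function field. By Theorem \ref{thm:main}, after replacing $U$ by $U^{\op}$ if necessary, there is a filtered $F$-isomorphism $R'\cong R$.

The map $U_F\to R$ is bijective in degrees less than $h$, and $U_F$ is defined by relations of degree $h-1$. Hence $U_F$ is the algebra generated by the vector space $R_{\le h-1}$, with the same unit, subject to the multiplication table for products of total degree less than $h$. It follows that $U'_F\cong U_F$. For the same reason, filtered isomorphisms $U'\to U$ are the points of a $k$-scheme of finite type. This scheme has an $F$-point, so it has a $k$-point.

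For the converse we need an anti-automorphism of $\Frac(U)$. A Geiser involution provides one. If $d=2$ we take $Y=R$. If $d=3$ we take $Y$ as in Lemma \ref{lem:blowup}, for any $p\in E(k)$.
\end{proof}

\begin{corollary}\label{cor:P3}
Let $C$ and $C'$ be central extensions of quadratic Sklyanin algebras.
\begin{enumerate}
\item $\Frac_0(C)\cong\Frac_0(C')$ if and only if $C'\cong C$ or $C'\cong C^{\op}$ as graded algebras.
\item $\Frac_0(C)$ is not isomorphic to $\Frac(\Frac_0(A)[u])$ for any three dimensional Sklyanin algebra $A$, nor to the function field of a four dimensional Sklyanin algebra.
\end{enumerate}
\end{corollary}
\begin{proof}
The algebra $C$ is the Rees algebra of the filtered deformation $U=C/(\zeta-1)$, and $\Frac_0(C)=\Frac(U)$. This gives (1).

For (2), by Theorem \ref{thm:main}(1) it suffices to write each of these skew fields as the function field of an elliptic algebra of degree greater than three over its centre. In the first case we take $A[g^{-1}]_0\otimes k(u)$, which has degree $9$ or $8$. A four dimensional Sklyanin algebra $A_4$ has a central regular sequence $\Omega_1,\Omega_2$ of degree two with quotient $B(H)$, where $\deg H=4$ \cite{SS}. Then $(A_4[\Omega_1^{-1}]_0\otimes k(u))/(\Omega_2\Omega_1^{-1}-u)$ is elliptic of degree $8$, with function field $\Frac_0(A_4)$.
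\end{proof}

\appendix

\section{Elliptic algebras of degree one and two admit an involution}\label{app:iota}

In this appendix we prove Theorem \ref{thm:iota}. The involution is easy to write down on $B$, and we show that there is no obstruction to lifting it.

\subsection{Hochschild cohomology of $B$}
Consider the graded $B$-bimodule $B^1=\bigoplus_nH^1(\Lscr_n)t^n$.

\begin{lemma}\label{lem:HH}
Let $B=B(H)$, of any degree. For $j\ne0$ we have $H^1(B,B)_j=0$ and $H^2(B,B)_j\cong H^0(B,B^1)_j$. Every derivation of $B$ of degree zero is a multiple of the Euler derivation.
\end{lemma}
\begin{proof}
As $B$ has a resolution by free graded bimodules of finite rank, its cohomology commutes with direct sums and field extensions. So we may assume that $F$ is algebraically closed and uncountable. For an orbit $\Omega\subset E(F)$, let $B_\Omega\subset Q$ be the ring of rational sections of the $\Lscr_n$ which are regular on $\Omega$. Taking principal parts gives an exact sequence of bimodules
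\begin{equation}\label{eq:cousin}
0\to B\to Q\to\bigoplus_\Omega Q/B_\Omega\to B^1\to0 .
\end{equation}

General sections avoid the countable set $\Omega$. Hence $B_\Omega$ is an Ore localization of $B$, and it is a skew Laurent ring over the Dedekind ring $O$ of functions regular on $\Omega$. So $H^*(B,B_\Omega)_j=H^*(B_\Omega,B_\Omega)_j$, and this group fits in a long exact sequence whose other terms are $H^*(O,(B_\Omega)_j)$. These are killed by the ideals in $O\otimes O$ of the diagonal and of the graph of $\tau^j$. For $j\ne0$ the two ideals are comaximal, so $H^*(B,B_\Omega)_j=0$. In the same way $H^*(B,Q)_j=0$. The first claim now follows from \eqref{eq:cousin}, the isomorphism being the composition of two connecting maps.

A derivation of degree zero extends to $Q$. There it has the form $ft^n\mapsto(\partial f+\phi_nf)t^n$, where $\partial$ is a derivation of $K$ commuting with $\tau$ and $\phi_{n+1}=\phi_n+\phi_1\circ\tau^n$. If $\partial\ne0$, its divisor is $\tau$-stable and hence zero. Then $\partial+\phi_2$ is a regular connection on $\Lscr_2$, which is impossible as $\deg\Lscr_2\neq0$. So $\partial=0$. Then $\phi_2$ and $\phi_3$ are constant, and hence so is $\phi_1$.
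\end{proof}

\subsection{The involution of $B$}
Now let $B=B(H)$ with $d=\deg H\le2$, and put $w=2/d$ and $\rho=\rho_H$. Rescaling $t$, we may assume that $H$ is effective, so that $\rho H=H$. Since $\rho\tau=\tau^{-1}\rho$, the formula
\[
\iota(ft^n)=(f\circ\rho\tau^{n-1})t^n
\]
defines an anti-involution of $Q$. The reflection $\rho\tau^{n-1}$ preserves $H_n$, so $\iota$ acts on $B$ and on \eqref{eq:cousin}. It fixes $t$. It also fixes $B_w$ pointwise, because $\rho\tau^{w-1}$ is the involution of the pencil $|H_w|$.

Multiplication of sections of two line bundles of degree at least two on $E$ is surjective, unless they are isomorphic of degree two \cite[Lemma 3.1]{Ro}. For $d=1$ we also have $B_3=tB_2+B_2t$, these being distinct planes. So $B$ is generated by two elements fixed by $\iota$, of degrees $1$ and $w$.

\begin{lemma}\label{lem:trace}
$\iota$ acts trivially on $B/[B,B]$.
\end{lemma}
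\begin{proof}
The map $\iota$ reverses words in the two generators. In a word of degree $j$ with $jd\le8$, one of the generators occurs at most twice. Such a word is a cyclic permutation of its reverse.

If $jd>8$, we show that $B_j\subset[B,B]$. Write $j=a+b$ with $ad=4$. The map
\[
B_a\otimes B_b\to B_j\oplus B_j,\qquad\alpha\otimes\beta\mapsto(\alpha\beta,\beta\alpha)
\]
is the restriction of sections of $\Lscr_a\boxtimes\Lscr_b$ to the disjoint curves $\Gamma_1=\{(q,\tau^aq)\}$ and $\Gamma_2=\{(\tau^bq,q)\}$ in $E\times E$. The line bundle $(\Lscr_a\boxtimes\Lscr_b)(-\Gamma_1-\Gamma_2)$ has self-intersection $4(jd-8)>0$ and positive degree on the fibres. So it is ample on this abelian surface, and its $H^1$ vanishes. The map is therefore surjective.
\end{proof}

For a Hochschild cochain put $\psi^\iota(a_1,\dots,a_n)=\iota\psi(\iota a_n,\dots,\iota a_1)$. This operation anticommutes with the differential $\delta$ on $0$-cochains, and commutes with it on $1$-cochains.

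\begin{lemma}\label{lem:trivial}
$\iota$ acts trivially on $H^2(B,B)_{-j}$ for $j>0$.
\end{lemma}
\begin{proof}
In view of these signs and Lemma \ref{lem:HH}, we must show that $\iota c=-c$ for every central $c\in B^1_{-j}$. By Serre duality, $c$ is determined by the map $B_j\to H^1(\Oscr_E)$, $b\mapsto cb$. Translations act trivially on $H^1(\Oscr_E)$, so $c'b=bc'$ whenever $c'\in B^1_{-n}$ and $b\in B_n$. Thus $c\alpha\beta=\beta c\alpha=c\beta\alpha$ when $\deg\alpha\beta=j$. By Lemma \ref{lem:trace} we get $c\,\iota(b)=cb$ for $b\in B_j$. Reflections act on $H^1(\Oscr_E)$ by $-1$, so $\iota(c)b=\iota(\iota(b)c)=-\iota(b)c=-cb$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iota}}
Uniqueness holds because $Y_{\le w}$ generates $Y$. For existence, choose a filtered linear involution $\theta$ of $Y$ which induces $\iota$ on $B$. Then $a*b=\theta(\theta b\cdot\theta a)$ is an associative product. Suppose that $a*b-ab$ lowers degrees by at least $j\ge1$. Its leading term $\psi$ is a $2$-cocycle of degree $-j$, and $\theta^2=1$ gives $\psi^\iota=-\psi$. By Lemma \ref{lem:trivial} we can write $\psi=\delta f$. Replacing $f$ by $(f-f^\iota)/2$, we may assume that $f^\iota=-f$.

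Lift $f$ to a linear map of $Y$ which lowers degrees by $j$ and satisfies $\theta f\theta=-f$. Then $\theta\exp(-f)$ is again an involution. The corresponding product is
\[
\exp(f)\bigl(\exp(-f)a*\exp(-f)b\bigr),
\]
and its difference with $ab$ lowers degrees by at least $j+1$. This process stabilizes on each $Y_{\le n}$. The limit is a filtered anti-involution inducing $\iota$ on $B$, which gives the statement about poles. On $Y_{\le w}$ it is a unipotent involution, hence the identity. \qed

\section{Completion along $E$ and Proposition \ref{prp:hat}}\label{app:hat}

The Rees algebra $T$ is noetherian and AS-Gorenstein of dimension three, because $T/\zeta T=B$. Put $\omega_T=H^3_{\mathfrak m}(T)^*$. It is free of rank one on each side, $\zeta$ acts centrally on it, and it is compatible with field extension. Local duality \cite{Ye,VdB1} gives isomorphisms of left modules
\[
H^i_{\mathfrak m}(N)^*\cong\Ext^{3-i}_T(N,\omega_T)
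\]
for finitely generated graded $N$, the duals being taken degreewise. We put $\omega=\omega_T/(\zeta-1)\omega_T$.

Let $\Mscr\in\QGr(T)$ be the image of the Rees module of $M$, and put $\Mscr_r=\Mscr/\zeta^r\Mscr$. All cohomology groups below are finite dimensional \cite{AZ}. The object $\Mscr_r$ is an iterated extension of shifts of $M|_E$, so its shifts have no higher cohomology. Put
\[
\widehat M_{\le n}=\varprojlim_rH^0(\Mscr_r(n)).
\]
Multiplication by $\zeta^r$ embeds $\widehat M_{\le n-r}$ in $\widehat M_{\le n}$, with quotient $H^0(\Mscr_r(n))$. So the union $\widehat M$ of these spaces is a formal module with boundary $M|_E$.

For $n\gg0$ we have $H^0(\Mscr(n))=M_{\le n}$ and $H^1(\Mscr(n))=0$. This gives exact sequences
\[
0\to H^0(\Mscr(n-r))\to M_{\le n}\to H^0(\Mscr_r(n))\to H^1(\Mscr(n-r))\to0 .
\]
By local duality, $\varprojlim_rH^i(\Mscr(-r))$ is the dual of $\Ext^{2-i}_R(M,\omega)$. This is zero for $i=0$ and is $(M^\sharp)^*$ for $i=1$. In the limit we obtain exact sequences of linearly compact spaces
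\[
0\to M_{\le n}\to\widehat M_{\le n}\to(M^\sharp)^*\to0\qquad(n\gg0).
\]
They are compatible with the action of $T$, and their union is the required sequence of $R$-modules.

Finally choose a continuous linear section $\sigma:(M^\sharp)^*\to\widehat M_{\le n}$. The class of the extension is represented by the derivation
\[
\xi(a)(\lambda)=\sigma(\lambda)a-\sigma(\lambda a).
\]
The map $\xi(a)$ is continuous and takes values in the finite dimensional space $M_{\le n+\deg a}$. Hence $\xi(a)\in M^\sharp\otimes M$. \qed

\end{document}
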